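\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\let\si=\sigma \let\la=\lambda \let\de=\delta \let\ve=\varepsilon
\let\Om=\Omega \let\De=\Delta \let\Ga=\Gamma \let\pa=\partial \let\vp=\varphi
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\boldsymbol P}\newcommand{\EE}{\boldsymbol E}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}\newcommand{\cW}{\mathcal W}\newcommand{\cK}{\mathcal K}
\newcommand{\ee}{\mathbf e}\newcommand{\one}{\mathbf 1}
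\DeclareMathOperator{\len}{len}\DeclareMathOperator{\conv}{conv}

\begin{document}

\title[Roughness of the random field Ising interface]
{On the roughness exponent of the interface in the random field Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ground-state interface of the 3d Ising model in a weak Gaussian random field is studied. Grinstein and Ma, and Villain, predicted that an interface of linear size $N$ has width $N^{2/3}$. We prove that the width is at least $N^{2/3-o(1)}$ for Lebesgue-almost every slope. We also prove that it is at most $N^{2/3+o(1)}$ for every slope with non-vanishing stiffness, which covers the normal at almost every point of the Wulff shape. The exponent is therefore exactly $2/3$ at almost every slope at which the surface tension has a non-degenerate Hessian. The lower bound, with the predicted exponent $(5-d)/3$, holds throughout the ordered phase in dimensions $3$ and $4$. The upper bound comes from a multi-scale analysis of the energy needed to confine the interface.
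\end{abstract}

\maketitle

\section{Introduction}

A basic question about a lattice system at phase coexistence is which of its Gibbs states can be observed. Besides its two pure phases, the Ising ferromagnet has their mixtures and, from dimension three on, the interface states of Dobrushin \cite{Do}. These additional states are expected to be fragile. Van Enter, Neto\v cn\'y and Schaap \cite{ENS}, continuing \cite{EMN}, made this precise in two dimensions at low temperature: symmetric i.i.d.\ boundary spins typically produce neither a mixture nor an interface. They suggested that the instability of interfaces should also matter when the disorder acts in the bulk. If the boundary condition forces an interface into such a system, the question becomes quantitative: how far does the disorder move it?

The standard model for this question is the random field Ising model. For $d\ge3$ its pure phases survive a weak field \cite{Im,BrK,DZ}. Its interfaces were analyzed in 1982 by Grinstein and Ma \cite{GM} and by Villain \cite{Vi}. Bending an interface of size $N$ by an amount $K$ should cost an elastic energy $K^2N^{d-3}$, and it can gain a field energy $(KN^{d-1})^{1/2}$. Balancing the two gives a width $N^\zeta$ with
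\begin{equation}\label{eq:zeta}
 \zeta=\frac{5-d}{3}
\end{equation}
This value is believed to be exact \cite{Fi}. In three dimensions it is $2/3$.

Most rigorous work concerns effective models of height functions. Bovier and K\"ulske proved localization and delocalization results for disordered solid-on-solid models \cite{BK94,BK96}. The work closest to ours is that of Dembin, Elboim and Peled \cite{DEP}, see also \cite{DEHP,OPW}. They proved \eqref{eq:zeta} for real-valued heights with a quadratic elastic energy in a Brownian environment. Their proof rests on an exact identity for the change of the energy under a shear. The Ising model has no such identity, and its interface has overhangs and is surrounded by droplets of all sizes. For the Ising model itself, Bassan, Gilboa and Peled \cite{BGP} localized the horizontal interface under weak bond disorder in $d\ge4$. Without disorder, Laslier and Lubetzky \cite{LL} proved Gaussian free field fluctuations for tilted interfaces in $d=3$. As far as we know, the exponent \eqref{eq:zeta} had not been obtained for the Ising interface, either as a lower or as an upper bound.

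In this paper we obtain both bounds in $d=3$. The elastic energy in the heuristic argument is proportional to the \emph{stiffness}, that is, to the Hessian of the surface tension. Our lower bound holds at almost every slope, the reason being that a convex function has a finite Hessian almost everywhere. Our upper bound holds wherever the stiffness does not vanish, and this is automatic at almost every point of the Wulff shape. The two statements refer to different measures on the set of directions. We do not prove that the stiffness is non-zero on a set of slopes of positive Lebesgue measure, although it is expected to be non-zero everywhere. The identity $\zeta=2/3$ is thus subject to a curvature condition of the kind familiar from first-passage percolation \cite{Ne,NP}. The two bounds, in the form just described, need no unproven hypothesis.

For the lower bound, the shear identity is replaced by submodularity and by the resulting convexity in the boundary data \cite{Lo,Mu}. For the upper bound we study the energy $\De(K)$ per unit area that is needed to confine the interface to a slab of thickness $K$. If $\De(K)$ is small, then stiffness forces the interface to be flat on large squares. It can then be described with little entropy, so that it gains little from the field, and this improves the bound on $\De(K)$. The iteration converges to the bound $K^{-1+o(1)}$, in agreement with \cite{LF}. We use the Peierls argument of Ding and Zhuang \cite{DZ}, and density estimates and calibrations as in the theory of plane-like minimal surfaces \cite{CL,CGN}. The union bound over coarse descriptions of a minimizer is in the spirit of \cite{Al}.

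The paper is organized as follows. Section~\ref{sec:setup} fixes the notation and Section~\ref{sec:results} contains the results. Sections~\ref{sec:geom} and \ref{sec:corr} represent the interface as a cut and introduce corridors. In Section~\ref{sec:over} we control the overhangs, in Section~\ref{sec:multi} we pass to larger scales, and in Section~\ref{sec:conf} we complete the upper bound. The lower bound is proven in Section~\ref{sec:bend}, and two postponed proofs are given in Section~\ref{sec:proofs}. The appendices contain a Peierls estimate and a lemma on planar paths.

\section{Set-up}\label{sec:setup}

We write the sites of $\Z^d$ as $y=(x,z)$ with $x\in\Z^{d-1}$, $z\in\Z$, and say that $y$ lies \emph{over} $x$. The formal Hamiltonian is
\begin{equation}
 H(\si)=-\sum_{\langle y,y'\rangle}\si_y\si_{y'}-\sum_y h_y\si_y
\end{equation}
where, under $\PP$, the $h_y$ are independent centered Gaussians of variance $\ve^2>0$. The disorder-averaged magnetization of the `+' phase at inverse temperature $\beta\in(0,\infty]$ is denoted by $m^*$.

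Let $Q_N=\{-N,\dots,N\}^{d-1}$, with outer boundary $\pa Q_N$. A function $\vp:\pa Q_N\to\R$ defines a boundary condition for the cylinder $Q_N\times\Z$: the spin at $(x,z)$ is $-1$ if $z\le\vp(x)$ and $+1$ otherwise. The Gibbs measure $\mu^\vp$ in the cylinder is a.s.\ unique, and for $\beta=\infty$ it is the point mass on the ground state. We write $\mu^\pm$ for the constant boundary conditions and $\mu^p$ for $\vp(x)=p\cdot x$. Given the \emph{slope} $p\in\R^{d-1}$, we put $n=(-p,1)$ and $\hat n=n/|n|$, and call $n\cdot y$ the \emph{height} of $y$.

Except in Theorem~\ref{thm:lower} and Section~\ref{sec:bend}, we take $d=3$ and $\beta=\infty$. Let $\si^p$ be the ground state in the cylinder. Let $W_N^+$ be the largest height of a site joined to a `$-$' boundary spin by a path of `$-$' spins of $\si^p$. Define $W_N^-$ in the same way, with the signs of both the spins and the heights reversed. The \emph{width} of the interface is
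\begin{equation}
 W_N(p)=\max\{W_N^+,W_N^-\}
\end{equation}
All spin clusters in the cylinder are a.s.\ finite, and so is $W_N$. Indeed, there are arbitrarily high and low cross-sections on which the field forces either sign.

The maximal and minimal ground states on $\Z^3$ are denoted by $\si^+$ and $\si^-$. We shall use the following \emph{exchange principle}. If $D$ is a finite component of $\{\si<\si'\}$, then exchanging $\si$ and $\si'$ on $D$ does not increase $H(\si)+H(\si')$. Almost surely there are no ties between energies. Hence, for two ground states in a domain, every finite component of $\{\si<\si'\}$ is attached to a boundary site at which $\si<\si'$. In particular, a finite `$-$' cluster of a ground state that is not attached to a `$-$' boundary spin lies in a `$-$' cluster of $\si^+$.

A site is \emph{active} if $\si^+_y\ne\si^-_y$. The set $\cA$ of active sites has no finite component. For $\Om\subset\Z^3$, let $\si^\Om$ equal $\si^-$ on $\Om$ and $\si^+$ elsewhere, and let $\pa\Om$ be the set of directed edges leaving $\Om$. Expanding the products of spins gives, in the sense of differences under finite changes of $\Om$,
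\begin{equation}\label{eq:cut}
 H(\si^\Om)=\bar J(\pa\Om)+\bar h(\Om)
\end{equation}
Here a function evaluated on a set means its sum over that set, and
\[
 \bar J_{yy'}=2\cdot\one_{\{y,y'\in\cA\}}\qquad
 \bar h_y=\one_{\{y\in\cA\}}\Bigl(2h_y+\sum_{y'\sim y}(\si^+_{y'}+\si^-_{y'})\Bigr)
\]
By symmetry $\EE\bar h_y=0$. Since $\si^\pm$ are ground states,
\begin{equation}\label{eq:hJ}
 |\bar h(A)|\le\bar J(\pa A)\qquad\text{for all finite }A
\end{equation}

A random function on sites or edges is \emph{stationary} if it is a translation covariant measurable function of $h$. The \emph{surface tension} is given by the cell formula
\begin{equation}\label{eq:tau}
 \tau(\nu)=\inf_v\EE\Bigl[\sum_{i=1}^3\bar J_{0\ee_i}|u(\ee_i)-u(0)|-\bar h_0v(0)\Bigr]
 \qquad u(y)=\nu\cdot y+v(y)
\end{equation}
where $\nu\in\R^3$ and $v$ runs over the bounded stationary functions. The sets $\{u\le t\}$ are bounded by interfaces with normal $\nu$, and \eqref{eq:tau} is their mean energy per unit area, multiplied by $|\nu|$. Throughout, $\ve_0$ is the constant of Proposition~\ref{prop:peierls}. The next lemma is proven in Section~\ref{sec:proofs}.

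\begin{lemma}\label{lem:norm}
For $\ve\le\ve_0$, the function $\tau$ is a norm on $\R^3$.
\end{lemma}

The \emph{Wulff shape} is the convex body $\cW=\{q:\,q\cdot\nu\le\tau(\nu)\text{ for all }\nu\}$.

\begin{definition}
The slope $p$ is \emph{stiff} if $\cW$ contains a ball that touches the plane $\{q:\,q\cdot n=\tau(n)\}$.
\end{definition}

If $q$ is the point of contact and $\kappa>0$ is the radius, the condition reads
\begin{equation}\label{eq:stiff}
 \tau(\nu)-q\cdot\nu\ge\kappa\,(|\nu|-\hat n\cdot\nu)\quad\text{for all }\nu,
 \qquad\tau(n)=q\cdot n
\end{equation}

\section{Results}\label{sec:results}

Our main result bounds the width of the three-dimensional interface from both sides.

\begin{theorem}\label{thm:main}
Let $d=3$, $\beta=\infty$, $0<\ve\le\ve_0$ and $\omega>0$.
\begin{enumerate}
\item[i)] For Lebesgue-almost every $p$, \ $\lim_N\PP\{W_N(p)\ge N^{2/3-\omega}\}=1$.
\item[ii)] For every stiff $p$, \ $\lim_N\PP\{W_N(p)\le N^{2/3+\omega}\}=1$.
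\end{enumerate}
\end{theorem}

\begin{remark}
Almost every boundary point of a convex body, with respect to area, is touched by a ball contained in the body \cite{Mc}. Hence, up to a lattice symmetry, part ii) applies to the normal at almost every point of $\pa\cW$.
\end{remark}

By Alexandrov's theorem, the convex function $p\mapsto\tau(-p,1)$ has a Hessian almost everywhere.

\begin{corollary}\label{cor:exact}
Under the same assumptions, for almost every $p$ at which this Hessian is non-degenerate,
\[
 \lim_{N\to\infty}\frac{\log W_N(p)}{\log N}=\frac23\qquad\text{in probability}
\]
\end{corollary}

\begin{proof}
Let $q=\nabla\tau(n)$. The function $\tau(\nu)-q\cdot\nu$ is non-negative, convex and homogeneous, and on the unit sphere it grows quadratically near $\hat n$. By convexity it has no other zero on the sphere, except possibly $-\hat n$. At $-n$ it equals $2\tau(n)>0$. So \eqref{eq:stiff} holds by compactness, and Theorem~\ref{thm:main} applies.
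\end{proof}

The lower bound is a consequence of a more general statement, which covers the whole ordered phase and concerns a positive fraction of the interface. With $z_x=\lfloor p\cdot x\rfloor$, define
\begin{equation}
 \pi_N(p,K)=\frac1{2|Q_N|}\sum_{x\in Q_N}\EE\bigl[(\mu^+-\mu^p)(\si_{(x,z_x+K)})
 +(\mu^p-\mu^-)(\si_{(x,z_x-K)})\bigr]
\end{equation}
This is the density of the wrong phase at distance $K$ from the plane.

\begin{theorem}\label{thm:lower}
Let $d\in\{3,4\}$, and let $\beta\in(0,\infty]$ and $\ve>0$ be such that $m^*>0$. There is $\eta>0$ and, for every $A>0$, a constant $C$ such that for all integers $N,K\ge1$,
\begin{equation}
 \mathrm{Leb}\bigl\{p\in[-A,A]^{d-1}:\,\pi_N(p,K)\le\eta\bigr\}
 \le C\Bigl(\frac{K}{N^{(5-d)/3}}\Bigr)^{1/2}
\end{equation}
\end{theorem}

The upper bound follows from the next estimate, which occupies Sections~\ref{sec:geom}--\ref{sec:conf}.

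\begin{proposition}\label{prop:key}
Let $\ve\le\ve_0$, let $p$ be stiff and $\de>0$. For all large $N$ and all powers of two $K\ge N^{2/3+\de}$,
\begin{equation}
 \PP\{6K<W_N^\pm\le12K\}\le\max\{N,K\}^2K^{-3+\de}
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\omega$ is small. For ii), take $\de=\omega/2$ and sum Proposition~\ref{prop:key} over the powers of two $K\ge N^{2/3+\omega}/12$.

For i), note that $m^*>0$ by Proposition~\ref{prop:peierls}. By Theorem~\ref{thm:lower} and the Borel--Cantelli lemma, almost every $p$ satisfies $\pi_M(p,K)>\eta$ for all large $M=2^j$, where $K=\lfloor M^{2/3}j^{-3}\rfloor$. Take $M$ within a factor two of $N^{1-\omega}$. The exchange principle gives
\[
 \pi_M(p,K)\le\PP\{W_M^+\ge K-1\}+\PP\{W_M^-\ge K-1\}
\]
Suppose that the first term is at least $\eta/2$; the other case is symmetric.

Place $N^\omega$ disjoint translates of the cylinder over $Q_M$ inside the one over $Q_N$, with their boundary planes at a height in $(-K/3-1,-K/3]$. Their ground states are independent. So, with probability tending to one, one of them, $\si'$, has a `$-$' path from its `$-$' boundary to height $K/3$. By Corollary~\ref{cor:regular}, we may also assume that no `$-$' cluster of $\si^+$ and no `+' cluster of $\si^-$ within distance $N^2$ of the origin has diameter $K/10$ or more.

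Suppose that $W_N<K/3$, and consider the part of the path that leads from height $0$ to height $K/3$. If $\si^p=+1$ at one of its sites, then the exchange principle joins this site by `+' spins of $\si^p$ to a site of height at most $-K/3$. That cluster is not attached to the `+' boundary, so it lies in a large `+' cluster of $\si^-$, which is excluded. Hence this part of the path lies in a `$-$' cluster of $\si^p$. This cluster is not attached to the `$-$' boundary, so it lies in a large `$-$' cluster of $\si^+$, which is again excluded. Thus $W_N\ge K/3\ge N^{2/3-\omega}$.
\end{proof}

\section{Geometrical representation of the model}\label{sec:geom}

We first remove the term $\bar h$ from \eqref{eq:cut}, which turns the energy into the capacity of a cut.

\begin{lemma}\label{lem:flow}
For every $q\in\cW$ there is a stationary antisymmetric function $f^q$ on the directed edges such that
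\[
 |f^q|\le\bar J\qquad\sum_{y'\sim y}f^q_{yy'}=-\bar h_y\qquad\EE f^q_{0\ee_i}=q_i
\]
\end{lemma}

\begin{proof}
The vectors $(u(\ee_i)-u(0))_{i\le3}$, with $u$ as in \eqref{eq:tau}, form a subspace of $L^1(\PP;\R^3)$. Since $q\in\cW$, the linear functional $q\cdot\nu+\EE[\bar h_0v(0)]$ on this subspace is dominated by the seminorm $\xi\mapsto\EE\sum_i\bar J_{0\ee_i}|\xi_i|$. By the Hahn--Banach theorem it extends to a functional $\EE\sum_if_{0\ee_i}\xi_i$ with $|f_{0\ee_i}|\le\bar J_{0\ee_i}$. Extend $f$ by stationarity and antisymmetry. Taking $v=0$ gives the mean. Taking $\nu=0$ and summing by parts gives the divergence.
\end{proof}

From now until the end of Section~\ref{sec:conf}, we fix $\ve\le\ve_0$, a stiff slope $p$, and $q,\kappa$ as in \eqref{eq:stiff}. Constants $c,C$ may depend on these. The \emph{capacity} of a directed edge is
\[
 \Ga_e=\bar J_e-f^q_e\in[0,4]
\]
Then \eqref{eq:cut} becomes $H(\si^\Om)=\Ga(\pa\Om)$.

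The \emph{cost} of a stationary function $l\ge0$ on the directed edges is $\langle l\rangle=\EE\sum_{y\sim0}\Ga_{0y}\,l(0,y)$. Writing $\nabla u(y,y')=u(y')-u(y)$, formula \eqref{eq:tau} becomes
\begin{equation}\label{eq:tau2}
 \tau(\nu)-q\cdot\nu=\inf_v\,\langle(\nabla u)_+\rangle
\end{equation}
For $\nu=n$ the left-hand side vanishes. The \emph{cost of confinement} is
\begin{equation}
 \De(K)=\inf\bigl\{\langle(\nabla u)_+\rangle:\ u(y)=n\cdot y+v(y),\ v\text{ stationary},\ |v|\le K\bigr\}
\end{equation}
It is non-increasing and tends to zero.

\section{Corridors}\label{sec:corr}

Let $K$ be a large power of two, and set
\[
 R=\lceil\log^3K\rceil\qquad S=[0,K^{10})^2\cap\Z^2\qquad S'=[K^4,K^{10}-K^4)^2\cap\Z^2
\]
The \emph{free region} $\cF$ is the slab of all sites over $S'$ with $|n\cdot y|\le K+1$. At the end of Section~\ref{sec:conf} we also need the slab \emph{with ridges}. For a power of two $M\in[2K,K^{3/2}]$, it is obtained by adding the sites over $S'$ with $(x_1\bmod M)<M/2$ and height in $[0,11K]$. The estimates below hold uniformly for both kinds of free region.

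A set $\Om$ is \emph{admissible} if outside $\cF$ it agrees with $\Om_0=\{y:\,n\cdot y\le0\}$. Let $\bar\Om$ be an admissible set minimizing $H(\si^\Om)$. The energy does not depend on the membership of inactive sites. We put an inactive site of $\cF$ into $\bar\Om$ if and only if a chosen nearest active site belongs to $\bar\Om$.

\begin{definition}
A \emph{brick} is a lattice cube in $[-K^{11},K^{11}]^3$, or the set of sites over a square $B\subset S$ with height $\le w$, or with height $>w$, where $w$ is an integer and $|w|\le20K$. A \emph{corridor} $\cC$ with $m$ bricks is a non-empty family consisting of all admissible sets that contain some prescribed bricks and avoid some others, $m$ in total.
\end{definition}

Let $\pa_S\Om$ be the set of edges of $\pa\Om$ that start over $S$, and put
\begin{equation}
 X(\cC)=\frac1{|S|}\,\EE\min_{\Om\in\cC}\Ga(\pa_S\Om)
\end{equation}
This is a deterministic function of $\cC$. We shall often choose $\cC$ depending on the realization of the field, and then evaluate this function at the chosen corridor. The next lemma justifies the procedure.

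\begin{lemma}\label{lem:transfer}
With probability at least $1-K^{-60}$, every corridor $\cC$ with $m$ bricks that contains $\bar\Om$ satisfies
\begin{equation}
 X(\cC)\le\De(K)+2R^4\sqrt{Km/|S|}+K^{-5}
\end{equation}
\end{lemma}

\begin{proof}
Let $\cC_0$ be the corridor without bricks. Take $u$ within $K^{-6}$ of the infimum defining $\De(K)$. For $t\in[0,1]$, the set that equals $\{u\le t\}$ over $S'$ and $\Om_0$ elsewhere is admissible. By the coarea formula and stationarity,
\[
 \int_0^1\EE\,\Ga(\pa_S\{u\le t\})\,\mathrm dt=|S|\,\langle(\nabla u)_+\rangle
\]
The modification outside $S'$ adds $O(K^{14})$ edges. Hence $X(\cC_0)\le\De(K)+CK^{-6}$.

Put $Y_\cC=\min_{\Om\in\cC}[H(\si^\Om)-H(\si^{\Om_0})]$, so that $\EE Y_\cC-\EE Y_{\cC_0}=|S|(X(\cC)-X(\cC_0))$. Define $\tilde Y_\cC$ through \eqref{eq:cut} with two changes. Replace $\si^\pm_y$ by the ground state at $y$ in the cube of radius $R+1$ around $y$, with `$\pm$' boundary condition, and truncate $\bar h$ at $\pm12$. By \eqref{eq:hJ} and Corollary~\ref{cor:regular}, with probability at least $1-K^{-100}$ we have $\tilde Y_\cC=Y_\cC$ for all $\cC$. Both variables are $O(K^{21})$, so their means differ by at most one.

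The variable $\tilde Y_\cC$ depends on at most $CK|S|$ fields, and changing one of them changes it by at most $CR^3$. By McDiarmid's inequality,
\[
 \PP\bigl\{|\tilde Y_\cC-\EE\tilde Y_\cC|>R^4\sqrt{(m+1)K|S|}\bigr\}\le2e^{-cR^2(m+1)}
\]
There are at most $K^{50m}$ corridors with $m$ bricks, so these bounds can be summed over all corridors. Finally, $\bar\Om\in\cC$ implies $Y_\cC=Y_{\cC_0}$.
\end{proof}

We denote by $\cG$ the intersection of this event with the one in Corollary~\ref{cor:regular}. Then $\PP(\cG)\ge1-K^{-50}$.

Conversely, a corridor produces stationary objects. Choose a minimizer $\Om(h)\in\cC$ measurably. For $\eta\in\Z^3$, let $\Om^\eta=\eta+\Om(h_{\eta+\cdot})$, which is a minimizer for the translated corridor in the \emph{same} field. Define
\begin{equation}\label{eq:len}
 \len(e)=\frac1{|S|}\,\#\{\eta:\ e\in\pa\Om^\eta,\ e-\eta\text{ starts over }S\}
\end{equation}
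This function is stationary, and $\langle\len\rangle=X(\cC)$.

\begin{lemma}\label{lem:average}
If the bricks of $\cC$ cover all but at most $K|S|/2$ sites of $\cF$, then $\De(K/2)\le X(\cC)+K^{-5}$.
\end{lemma}

\begin{proof}
Let $v=|S|^{-1}\sum_\eta(\one_{\Om_0+\eta}-\one_{\Om^\eta})$. This is a stationary function with values in a deterministic interval of length $K/2$. After subtracting a constant, $|v|\le K/2$. For an edge $e=(y,y')$, only those $\eta$ for which $y-\eta$ lies over $S$ contribute to $\nabla v(e)$. The half-spaces contribute $-n\cdot(y'-y)+O(K^{-10})$, and the sets $\Om^\eta$ contribute at most $\len(e)$. So $u=n\cdot y+v$ satisfies $(\nabla u)_+\le\len+CK^{-10}$.
\end{proof}

\section{Absence of large overhangs}\label{sec:over}

This section is the zeroth step of the multi-scale analysis. Let $\la$ be a power of two with $\la_0\le\la\le K^{1/100}$, where $\la_0$ is a large constant, and put
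\[
 s=K/\la\qquad\rho=s/\la^3
\]
A dyadic cube of side $\rho$ is \emph{mixed} if the concentric cube of side $3\rho$ meets both $\bar\Om$ and its complement. The following regularity properties are proven in Section~\ref{sec:proofs}. The constants do not depend on $\la$.

\begin{lemma}\label{lem:regular}
On $\cG$, the following holds within distance $K^2$ of $\cF$.
\begin{enumerate}
\item[i)] The ball of radius $s/2$ around a site of $\bar\Om$ contains at least $cs^3$ sites of $\bar\Om$. The same is true for the complement.
\item[ii)] A cube of side $t\ge\rho$ meets at most $C(t/\rho)^2$ mixed cubes.
\end{enumerate}
\end{lemma}

\begin{definition}
A square $B\subset S$ is \emph{$k$-flat} if there is an integer $w$ such that, over $B$, the set $\bar\Om$ contains all sites of height $\le w$ and no site of height $>w+k$.
\end{definition}

For an integer $k\le K$, this property is expressed by two bricks.

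\begin{proposition}\label{prop:base}
There is an integer $C_1$, independent of $\la$, such that on $\cG$ the dyadic squares of side $s$ that are not $C_1s$-flat cover at most a fraction
\begin{equation}\label{eq:z}
 \mathsf z=\la^{18}\bigl(\De(K)+R^8/K\bigr)
\end{equation}
of $S$.
\end{proposition}

\begin{proof}
Fix a smooth $\chi:\R^3\to[0,1]$ with integral one, supported in the unit ball and positive in its interior. For $y\in\R^3$, put $\chi_y=\chi((\cdot-y)/s)$ and
\[
 \phi(y)=s^{-3}\sum_{y'\in\bar\Om}\chi_y(y')\qquad\nu(y)=-\nabla\phi(y)
\]
Then $|\nu|\le C/s$. With a small constant $c_0$, call a point $y$ within distance $K^2/2$ of $\cF$ \emph{tilted} if
\[
 |\nu(y)|-\hat n\cdot\nu(y)\ge c_0\la^{-2}/s
\]

\emph{Step 1: there are few tilted points.} Let $\cT$ be a maximal $3s$-separated set of tilted points. Let $\cC$ be the corridor prescribing $\bar\Om$ on all non-mixed cubes within distance $2s$ of $\cT$. It has at most $C\la^9|\cT|$ bricks. We estimate $X(\cC)$, regarding $\cC$, $\bar\Om$ and $\cT$ as fixed.

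For $y\in\cT$, the point $q_y=q+\kappa(\nu(y)/|\nu(y)|-\hat n)$ lies in $\cW$. The flow $g=f^{q_y}-f^q$ is bounded and divergence-free, has mean $q_y-q$, and satisfies $g\le\Ga$. Let $\chi_y(e)$ be the average of $\chi_y$ over the endpoints of $e$. For every $\Om$,
\[
 \sum_{e\in\pa\Om}\chi_y(e)\,g_e
 =\frac12\sum_{y'\in\Om}\ \sum_{y''\sim y'}\bigl(\chi_y(y'')-\chi_y(y')\bigr)g_{y'y''}
\]
A set $\Om\in\cC$ differs from $\bar\Om$ on at most $Cs^2\rho$ sites near $y$, by Lemma~\ref{lem:regular}. So we may replace $\Om$ by the fixed set $\bar\Om$ on the right, with an error $Cs\rho=Cs^2\la^{-3}$. After this replacement, the expectation is
\[
 s^3(q_y-q)\cdot\nu(y)+O(s)\ge\kappa c_0\la^{-2}s^2-Cs
\]
The functions $\chi_y$ have disjoint supports over $S$. Therefore $X(\cC)\ge c\la^{-4}K^2|\cT|/|S|$. Comparing with Lemma~\ref{lem:transfer}, we find
\begin{equation}\label{eq:T}
 K^2|\cT|/|S|\le C\la^{17}\bigl(\De(K)+R^8/K\bigr)
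\end{equation}

\emph{Step 2: a square that is not flat lies near a tilted point.} If a square of side $s$ is not $C_1s$-flat, then over it there are $y\in\bar\Om$ and $y'\notin\bar\Om$ with
\[
 C_1s-1\le t:=n\cdot(y-y')\le13K
\]
By Lemma~\ref{lem:regular}, $\phi(y)\ge c_2$ and $\phi(y')\le1-c_2$ for a constant $c_2>0$.

Suppose that there is no tilted point within distance $CK$ of $y$. There we have $|\nu-|\nu|\hat n|\le C\sqrt{c_0}/K$. So $\phi$ increases at rate at most $C\sqrt{c_0}/K$ in any direction along which the height does not decrease. If $c_0$ is small, it follows that $c_2/2\le\phi\le1-c_2/2$ on the ball of radius $t/(4|n|)$ around the midpoint of $y$ and $y'$, because all heights in this ball lie between those of $y'$ and $y$.

Hence, both $\bar\Om$ and its complement occupy a positive proportion of every ball of radius $s$ contained in this ball. By the isoperimetric inequality on the grid of $\rho$-cubes, there are at least $c(s/\rho)^2$ mixed cubes near each such ball. In total we obtain $c(t/s)^3(s/\rho)^2$ mixed cubes. For large $C_1$ this contradicts Lemma~\ref{lem:regular}.

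Thus all squares that are not flat lie within distance $CK$ of the projection of $\cT$, and \eqref{eq:T} completes the proof.
\end{proof}

This already gives a first polynomial bound.

\begin{corollary}\label{cor:apriori}
$\De(K)\le K^{-1/3}$ for all large $K$.
\end{corollary}

\begin{proof}
Take the slab without ridges, a large constant $\la$, and any field in $\cG$. Let $\cC$ consist of two bricks for each $C_1s$-flat dyadic square of side $s$. Since $\mathsf z\to0$, at most $(C_1s+3K\mathsf z)|S|\le K|S|/2$ sites remain uncovered. Lemmas~\ref{lem:transfer} and \ref{lem:average} give $\De(K/2)\le\De(K)+CR^4K^{-1/2}$. Now sum over the powers of two, using $\De(\infty)=0$.
\end{proof}

\section{Multi-scale analysis of the oscillations}\label{sec:multi}

Fix $0<\de\le1/100$ and let $\la$ be the largest power of two not exceeding $K^\de$. Put
\[
 \bar\De=\De(s)+1/K
\]
Let $\ell$ be the largest power of two with $\bar\De\le c_1(s/\ell)^2$, where $c_1$ is a small constant. For large $K$ we have $s\le\ell\le K^{3/2}$.

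The first lemma is a Poincar\'e inequality for corridors, and it is deterministic. It states that a cheap corridor cannot oscillate much, since otherwise its translates could be assembled into a tilted interface that is too cheap.

\begin{lemma}\label{lem:poincare}
Let $\cC$ be a corridor, $Z\subset S$, $w:\Z^2\setminus Z\to\Z$, and let $k\ge s$ be an integer. Assume that, over each $x\notin Z$, the sets in $\cC$ contain all sites of height $\le w(x)$ and no site of height $>w(x)+k$. Define
\[
 G_t(\xi)=\frac1{|S|}\,\#\{x:\ x,x+\xi\notin Z,\ w(x)-w(x+\xi)>t\}
\]
Then, for $s\le r\le2\ell$ and $\xi\in\Z^2$ with $|\xi|\le r$,
\begin{equation}
 G_{Ck}(\xi)\le C\Bigl(\bigl(X(\cC)+K^{-2}\bigr)\frac{r^2}{s^2}+\frac{|Z|}{|S|}\Bigr)
\end{equation}
\end{lemma}

\begin{proof}
Let $T=C_2(X(\cC)+K^{-2})r^2/s^2$, with a large constant $C_2$. Call a nearest-neighbor path $\gamma$ in $\Z^2$ \emph{level} if it has at most $K^3$ steps and
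\[
 G_{5k}(\gamma_j-\gamma_i)\le T\qquad\text{for all }i\le j
\]
We claim that for every unit vector $\ee\in\R^2$ there is a level path whose displacement $\xi$ satisfies $\ee\cdot\xi\ge r$.

Suppose that this fails for some $\ee$. Choose $u_0$ with $|u_0(y)-n\cdot y|\le s$ and $\langle(\nabla u_0)_+\rangle\le\De(s)+K^{-2}$. With $\len$ as in \eqref{eq:len}, give the directed edges of $\Z^3$ the lengths
\[
 l=2(\nabla u_0)_++\frac{\len}{T}+K^{-2}=\nabla u_0+l'
 \qquad l'=|\nabla u_0|+\frac{\len}{T}+K^{-2}
\]
Consider a path in $\Z^3$ along which $\ee\cdot x$ increases by at least $r$. We show that its $l'$-length is at least $s$. This is clear if it has more than $K^3$ edges. It is also clear if two of its sites differ in height by $3k$ or more, thanks to the term $|\nabla u_0|$.

In the remaining case, its projection is not level. So it has a subpath from some $y$ to some $y'$, with horizontal displacement $\xi$, such that $G_{5k}(\xi)>T$ and $n\cdot(y'-y)>-3k$. Let $x$ be counted in $G_{5k}(\xi)$, and let $y''$ be one of the $k$ sites over $x$ with height in $(w(x)-k,w(x)]$. Every set in $\cC$ contains $y''$ and does not contain $y''+y'-y$. Hence the subpath uses an edge of $\pa\Om^\eta$ for $\eta=y-y''$. Outside $S'$ we have $-k-1<w<1$, so $x$ or $x+\xi$ lies in $S'$, and the subpath shifted by $-\eta$ stays over $S$. Thus $\eta$ is counted in \eqref{eq:len}. The subpath therefore has $\len$-length at least $kT$, as required.

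Now take any path from $y'$ to $y$, and cut it each time $\ee\cdot x$ has increased by at least $r$ since the previous cut. Each complete piece advances by less than $2r$ and has $l'$-length at least $s$. With $\theta=s/(2r)$ and $\nu=n+\theta(\ee,0)$, the $l$-length of the path is therefore at least $\nu\cdot(y-y')-3s$. Let $\mathrm{dist}_l$ be the directed distance, and define
\[
 u(y)=\inf_{y'}\bigl[\nu\cdot y'+\mathrm{dist}_l(y',y)\bigr]
\]
Then $u(y)-\nu\cdot y$ is bounded and stationary, and $(\nabla u)_+\le l$. By \eqref{eq:stiff} and \eqref{eq:tau2},
\[
 c\,\theta^2\le\langle l\rangle\le2\De(s)+X(\cC)/T+CK^{-2}\le C(c_1+1/C_2)\,\theta^2
\]
This is false if $c_1$ is small and $C_2$ is large, and the claim is proven.

By the claim and Proposition~\ref{prop:planar}, every $\xi$ with $|\xi|\le r$ is a sum of a bounded number of displacements of level paths. The lemma now follows from the inequality
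\[
 G_{t+t'}(\xi+\xi')\le G_t(\xi)+G_{t'}(\xi')+|Z|/|S|\qedhere
\]
\end{proof}

For an integer $k\in[C_1s,K/8]$, let $\mathsf n(k)$ be the number of dyadic squares in $S$, with sides between $s$ and $\ell$, that are not $k$-flat. Put
\[
 \Theta(k)=s^2\bigl(\mathsf n(k)/|S|+\ell^{-2}\bigr)
\]
Let $\cC_k$ be the corridor with two bricks for each maximal $k$-flat square in this range of sides. Such a square has side $\ell$ or a parent that is not $k$-flat. So $\cC_k$ has at most $8\Theta(k)|S|/s^2$ bricks, and on $\cG$ Lemma~\ref{lem:transfer} gives
\begin{equation}\label{eq:XCk}
 X(\cC_k)\le\De(K)+K^{-5}+CR^4\la\sqrt{\Theta(k)/K}
\end{equation}

\begin{proposition}\label{prop:multi}
For large $K$ there is $k\in[C_1s,K/8]$ such that $\Theta(k)\le\la^{20}\bar\De$ on $\cG$.
\end{proposition}

\begin{proof}
We first compare the thresholds $k$ and $Rk$, assuming $C_1s\le k\le K/(8R)$. Let $Z$ be the union of the dyadic squares of side $s$ that are not $k$-flat. By Proposition~\ref{prop:base}, $|Z|\le\mathsf z|S|$. The bricks of $\cC_k$ define a function $w$ on $S\setminus Z$, constant on the dyadic squares of side $s$. Set $w=0$ outside $S$, and apply Lemma~\ref{lem:poincare}.

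Call a dyadic square of side $r\in[2s,\ell]$ \emph{steep} if it does not meet $Z$ and the median of $w$ on it differs by more than $Ck$ from the median on one of its four children. A steep square contains at least $r^4/16$ ordered pairs $x,x'$ with $w(x)-w(x')>Ck$. Summing the bound of the lemma over $|\xi|\le2r$, we see that the number of steep squares of side $r$ is at most
\[
 C\bigl(X(\cC_k)+K^{-2}+\mathsf z\bigr)|S|/s^2
\]

Consider a dyadic square that does not meet $Z$ and contains no steep square. Following the medians down to side $s$ shows that $w$ oscillates on it by at most $Ck\log K$. Hence it is $Rk$-flat. There are $O(\log K)$ scales, and each square has $O(\log K)$ ancestors. Therefore
\[
 \Theta(Rk)\le R\bigl(X(\cC_k)+K^{-2}+\mathsf z\bigr)+s^2/\ell^2
\]
Insert \eqref{eq:z}, \eqref{eq:XCk} and $s^2/\ell^2\le C\bar\De$. With $A=\la^{19}\bar\De\ge\la^{19}/K$, we get for large $K$
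\[
 \frac{\Theta(Rk)}A\le\frac12+\frac12\sqrt{\frac{\Theta(k)}A}
\]
Initially $\Theta(C_1s)/A\le K$. After $I$ iterations, $\Theta(R^IC_1s)/A\le K^{2^{-I}}$. Choose $I$ with $2^{-I}\le\de/2$, so that this is at most $\la$. Since $I$ does not depend on $K$, we have $R^IC_1s\le K/8$ for large $K$.
\end{proof}

\section{The cost of confinement}\label{sec:conf}

We can now close the iteration.

\begin{proposition}\label{prop:Delta}
$\De(K)=O(K^{-\alpha})$ for every $\alpha<1$.
\end{proposition}

\begin{proof}
Take the slab without ridges, a field in $\cG$, and $k$ as in Proposition~\ref{prop:multi}. Corollary~\ref{cor:apriori} and $\la\le K^{1/100}$ give $\mathsf z\to0$. So the bricks of $\cC_k$ leave at most $(k+3K\mathsf z)|S|\le K|S|/2$ sites uncovered. By Lemma~\ref{lem:average} and \eqref{eq:XCk},
\begin{equation}
 \De(K/2)-\De(K)\le\la^{12}\sqrt{\bar\De/K}
\end{equation}
Suppose that $\De(K)=O(K^{-\alpha})$ for some $\alpha\in(0,1)$. Then $\bar\De=O(\la K^{-\alpha})$, and the right-hand side is $O(K^{13\de-(1+\alpha)/2})$. Summing over the powers of two gives the same bound for $\De(K)$. As $\de$ is arbitrary, $\alpha$ can be replaced by any number smaller than $(1+\alpha)/2$. The only fixed point of this map is $1$.
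\end{proof}

\begin{corollary}\label{cor:flat}
Let $\de'>0$ and let $K$ be large. On $\cG$, for every power of two $M\in[K,K^{3/2}]$, at most a fraction $M^2K^{-3+\de'}$ of the dyadic squares of side $M$ in $S$ fail to be $K/8$-flat.
\end{corollary}

\begin{proof}
With $k$ as in Proposition~\ref{prop:multi}, this fraction is at most $\Theta(k)M^2/s^2$. For $M>\ell$ this holds trivially, because the bound exceeds one. By Propositions~\ref{prop:multi} and \ref{prop:Delta}, $\Theta(k)/s^2\le CK^{-3+24\de}$. Take $\de$ small.
\end{proof}

It remains to compare the confined interface with the unconstrained one. This is the purpose of the ridges.

\begin{proof}[Proof of Proposition~\ref{prop:key}]
We treat $W_N^+$. The argument allows the boundary plane to be displaced by one unit, so that $W_N^-$ is covered by the symmetry $(y,\si,h)\mapsto(-y,-\si,-h)$.

Let $M$ be the smallest power of two with $M\ge10\max\{N,K\}$, and use the slab with ridges of period $M$. By Corollary~\ref{cor:flat} with $\de'=\de/2$, there is a fixed dyadic square $B\subset S'$ of side $M$ such that
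\[
 \PP\bigl(\cG\cap\{B\text{ is $K/8$-flat}\}\bigr)\ge1-CM^2K^{-3+\de/2}
\]
We work on this event and write $\bar\si=\si^{\bar\Om}$. One half of $B$ carries no ridge, and over it $\bar\Om$ has no site above height $K+1$. By flatness, $\bar\si=\si^+$ above height $2K$ over all of $B$.

Translate the cylinder $Q_N\times\Z$ so that it lies over the other half of $B$, with its boundary plane at a height in $[-2K,-2K+1)$. Let $\si$ be its ground state, and suppose that $6K<W_N^+\le12K$ for this translate. Then the `$-$' clusters of $\si$ attached to the `$-$' boundary stay below height $11K$, and one of them reaches height $4K$.

Let $y$ be a site of that cluster with non-negative height. We claim that $\bar\si_y=-1$. Otherwise, let $D$ be the component of $y$ in $\{\si<\bar\si\}$ within the cylinder. It lies below height $11K$. It also lies above height $-3K/2$, since $\bar\si=\si^-$ below height $-K-1$ and the `+' clusters of $\si^-$ are small on $\cG$. So $D$ is not attached to the `$-$' boundary.

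By the exchange principle, flipping $\bar\si$ on $D$ strictly lowers its energy. Taking afterwards the maximum with the ground state $\si^-$ does not raise the energy. The resulting configuration is $\si^\Om$ with $\Om=\bar\Om\cup(D\cap\cA)$. The added sites are not in $\bar\Om$, so their heights are at least $-K-1$. They lie in the slab or in the ridge, and so $\Om$ is admissible. This contradicts the minimality of $\bar\Om$ and proves the claim.

Hence $\bar\si$, and with it $\si^+$, has a `$-$' path from height $2K$ to height $4K$. This is impossible on $\cG$.
\end{proof}

\section{Bending of the interface}\label{sec:bend}

In this section we prove Theorem~\ref{thm:lower}, so $d\in\{3,4\}$ and $\beta\in(0,\infty]$. Let $F(\vp)$ be the free energy of the cylinder with boundary condition $\vp$, minus the one with boundary condition $\vp\equiv0$. For $\beta=\infty$, free energy means ground-state energy. Flipping one boundary spin changes $F$ by at most $2$. By the FKG inequality, for every field,
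\begin{equation}\label{eq:sub}
 F(\vp\vee\vp')+F(\vp\wedge\vp')\le F(\vp)+F(\vp')
\end{equation}
Define $\bar F(\vp)=\int_0^1\EE F(\vp+t)\,\mathrm dt$.

\begin{lemma}\label{lem:convex}
The function $\bar F$ is convex, and $\bar F(\vp+t)=\bar F(\vp)+\gamma t$ for a constant $\gamma$. Its restriction $\bar F(p)$ to the linear functions $p\cdot x$ is $CN^{d-1}$-Lipschitz.
\end{lemma}

\begin{proof}
By vertical translation invariance, $\gamma=\EE[F(\vp+1)-F(\vp)]$ does not depend on $\vp$. This gives the identity. On each unit cube of $\R^{\pa Q_N}$ with integer corners, $\bar F$ is the Lov\'asz extension of the set function $\EE F$. The latter is submodular by \eqref{eq:sub}, so $\bar F$ is convex on the cube \cite{Lo}. Every $\vp$ can be moved into the interior of such a cube by adding a constant. Hence $\bar F$ is locally convex, and so convex. Finally, $|\bar F(\vp)-\bar F(\vp')|\le2\sum_x|\vp(x)-\vp'(x)|$.
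\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\cL$ be the set of slopes in the statement, and assume that its measure $|\cL|$ is positive. With a small $c_0=c_0(A)$, put
\[
 a=c_0|\cL|\qquad\theta=\frac{20K}{aN}
\]
If $\theta>1$, then $|\cL|\le CK/N$ and we are done. So let $\theta\le1$. Enumerate the vectors $\pm\ee_i\in\R^{d-1}$ as $\mathbf f_1,\dots,\mathbf f_J$, where $J=2(d-1)$.

\emph{Step 1: choice of slopes.} Consider the points $p\in\cL$ for which $\cL$ does not meet $p+[a\theta,\theta]\mathbf f_j$. Two such points on a segment of length $\theta$ parallel to $\mathbf f_j$ are less than $a\theta$ apart. So these points have measure at most $Ca$. Next, by Lemma~\ref{lem:convex}, the non-negative function
\[
 \mathcal D(p)=\sum_{j=1}^J\bigl[\bar F(p+\theta\mathbf f_j)-\bar F(p)\bigr]
\]
has integral at most $C\theta^2N^{d-1}$ over $[-A,A]^{d-1}$. Hence, if $c_0$ is small, there are $p\in\cL$ and $s_j\in[a\theta,\theta]$ such that
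\[
 p+s_j\mathbf f_j\in\cL\quad\text{for all }j\qquad\mathcal D(p)\le C\theta^2N^{d-1}/a
\]

\emph{Step 2: a pyramid.} Put
\[
 \vp_0(x)=p\cdot x\qquad\vp_j(x)=p\cdot x+s_j(N+1+\mathbf f_j\cdot x)
\]
On $\pa Q_N$ we have $\vp_1\wedge\dots\wedge\vp_J=\vp_0$. Let $\psi_1=\vp_0$, and let $\psi_j=(\vp_1\wedge\dots\wedge\vp_{j-1})\vee\vp_j$ for $j\ge2$. Then $\sum_{j\ge1}\psi_j=\sum_{j\ge1}\vp_j$ on $\pa Q_N$. Repeated use of \eqref{eq:sub} gives, for every $t$ and every field,
\begin{equation}\label{eq:defect}
 \Xi_t:=\sum_{j=1}^JF(\vp_j+t)-\sum_{j=1}^JF(\psi_j+t)\ge0
\end{equation}
Let $L$ be an affine minorant of $\bar F$ that touches it at $\vp_0$. By Lemma~\ref{lem:convex}, the function $\bar F-L\ge0$ is invariant under adding constants. It is also non-decreasing along rays from $\vp_0$. Since $\sum L(\psi_j)=\sum L(\vp_j)$,
\[
 \int_0^1\EE\,\Xi_t\,\mathrm dt\le\sum_{j=1}^J(\bar F-L)(\vp_j)\le\mathcal D(p)
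\]
Fix $t\in[0,1]$ with $\EE\,\Xi_t\le\mathcal D(p)$.

\emph{Step 3: the gain from the field.} Let
\[
 V=\{(x,z):\ \|x\|_\infty\le N/2,\ K+2\le z-p\cdot x<2K+2\}
\]
Over the base of $V$ we have $\vp_j\ge\vp_0+10K$ for $j\ge1$. So $V$ lies at least $K+1$ above the plane $\vp_0+t$, and at least $K+2$ below the planes $\vp_j+t$. All these slopes belong to $\cL$. By monotonicity in the boundary condition and vertical translation invariance,
\begin{equation}\label{eq:small}
 \EE\sum_{y\in V}\Bigl[(\mu^+-\mu^{\vp_0+t})(\si_y)+\sum_{j=1}^J(\mu^{\vp_j+t}-\mu^-)(\si_y)\Bigr]
 \le C\eta|V|
\end{equation}
where $C$ depends only on $d$.

Now replace $h$ by $h-b\one_V$, with $0\le b\le b_0=c\,\ve m^*|V|^{-1/2}$. This changes the law of the field by at most $cm^*$ in total variation. For small $c$ and $\eta$, the left-hand side of \eqref{eq:small} therefore stays below $m^*|V|$. For the same reason, $\EE(\mu^+-\mu^-)(\si_y)$, which is at least $2m^*$ at $b=0$, stays above $3m^*/2$. Using $\mu^{\psi_j+t}\ge\mu^-$ for $j\ge2$, we obtain
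\[
 \frac{\mathrm d}{\mathrm db}\,\EE\,\Xi_t
 =\EE\sum_{y\in V}\sum_{j=1}^J(\mu^{\vp_j+t}-\mu^{\psi_j+t})(\si_y)\le-\frac{m^*}2|V|
\]
But \eqref{eq:defect} also holds at $b=b_0$. Consequently,
\[
 c\sqrt{KN^{d-1}}\le\frac{m^*}2b_0|V|\le\mathcal D(p)\le\frac{CK^2N^{d-3}}{a^3}
\]
This gives $a^3\le C(K/N^{(5-d)/3})^{3/2}$, which is the claim.
\end{proof}

\section{Proofs}\label{sec:proofs}

This section contains the two proofs that were postponed.

\subsection{Proof of Lemma~\ref{lem:norm}}
By \eqref{eq:hJ} and the coarea formula, $\sum\bar hv\le\sum\bar J|\nabla v|$ for finitely supported $v$, the second sum being over unoriented edges. Apply this to a bounded stationary $v$ restricted to a large cube and take expectations. This gives $\tau(0)=0$, and hence $|\tau(\nu)|\le2\|\nu\|_1$. The function $\tau$ is convex, positively homogeneous and invariant under the symmetries of the cube. So it is either a norm or identically zero.

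Suppose that it is zero, and define $\Ga$ using $q=0$. Given $\de>0$, formula \eqref{eq:tau2} provides six functions $u$, with $\nu=\pm\ee_i$ and $\langle(\nabla u)_+\rangle\le\de$. Let $A_t$ be the set on which all of them are at most $t$. For large $K$, the coarea formula gives $t\in[K,2K]$ with
\[
 \EE[H(\si^{A_t})-H(\si^+)]=\EE\,\Ga(\pa A_t)\le C\de K^2
\]
On the other hand, $A_t$ contains the cube of radius $K/2$ around the origin, together with its $R$-neighborhood. Each site is active with probability at least $1/2$. So, with probability at least $1/3$, a quarter of the sites of this cube are active. The components of $\cA$ are infinite, and Corollary~\ref{cor:regular} bounds the expectation from below by $cK^2$. For small $\de$ this is a contradiction.\qed

\subsection{Proof of Lemma~\ref{lem:regular}}
Let $y\in\bar\Om$ be active. Let $A_r$ be its component in $\bar\Om\cap\cA$ within the cube of radius $r$ around $y$. As long as this cube does not meet $\Om_0\setminus\cF$, the set $\bar\Om\setminus A_r$ is admissible. Comparing it with $\bar\Om$ by means of \eqref{eq:cut}, we get
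\[
 0<H(\si^{A_r})-H(\si^+)=\bar J(\pa A_r)+\bar h(A_r)\le4\bigl(|A_{r+1}|-|A_r|\bigr)
\]
Thus $A_r$ grows at every step and has diameter at least $r$. For $r\ge R$, Corollary~\ref{cor:regular} then gives $|A_{r+1}|-|A_r|\ge c|A_r|^{2/3}$. Hence
\begin{equation}\label{eq:growth}
 |A_r|\ge cr^3\qquad r\ge2R
\end{equation}
The same holds for the complement of $\bar\Om$.

i) The claim is clear for sites within distance $s/4$ of $\Om_0\setminus\cF$. Any other site of $\bar\Om$ is within distance $C\sqrt K$ of an active site of $\bar\Om$, and \eqref{eq:growth} applies. The complement is treated in the same way.

ii) Only $O(t^2/\rho^2)$ of the mixed cubes in question have their $C\rho$-neighborhood not contained in $\cF$. To count the others, let $V$ be the concentric cube of side $Ct$ and let $\bar\si=\si^{\bar\Om}$. We use the notation of Appendix~\ref{ap:peierls}.

Replacing $\bar\Om$ by $\Om_0$ inside $V$ gives an admissible set, and a change of the boundary condition of $V$ costs $O(t^2)$. Together with \eqref{eq:hJ} for $A=\Om_0\cap V$, this yields
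\[
 H_V^+(\bar\si)\le H_V^+(\si^{\Om_0})+Ct^2\le H_V^+(\si^+)+Ct^2\le H_V^+(\si^{V,+})+Ct^2
\]
and similarly with the signs reversed. By \eqref{eq:peierls},
\begin{equation}\label{eq:area}
 \sum_D|\pa\bar D|\le Ct^2
\end{equation}
where $D$ runs over the clusters of $\bar\si$ in $V$, of either sign, with diameter at least $R$.

By \eqref{eq:growth}, each remaining mixed cube has a `$-$' cluster $D$ and a `+' cluster $D'$ which both contain $c\rho^3$ sites of its $C\rho$-neighborhood. Two disjoint clusters cannot surround each other, so $D'\cap\bar D=\emptyset$ or $D\cap\bar D'=\emptyset$. By the isoperimetric inequality in a cube, the neighborhood contains at least $c\rho^2$ edges of $\pa\bar D$ or of $\pa\bar D'$. The neighborhoods have bounded overlap, and \eqref{eq:area} gives the claim.\qed

\section{Concluding remarks and some open questions}

The results give a quantitative form to the instability of interfaces discussed in \cite{ENS}. An arbitrarily weak field leaves the pure phases of the three-dimensional model intact. Yet it displaces an interface of typical slope by a power of its size, and the predicted power cannot be exceeded where the stiffness is positive.

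The main open question is whether every slope, or almost every slope, is stiff. Our argument does not exclude that the Hessian of $\tau$ is degenerate almost everywhere. In that case Corollary~\ref{cor:exact} would be empty, although both parts of Theorem~\ref{thm:main} would remain in force.

The upper bound is restricted to weak fields through Appendix~\ref{ap:peierls}, and to zero temperature through the representation by cuts. It is also genuinely three-dimensional. It uses that an oscillation of size $k$ costs an energy of order $k^2$ on every horizontal scale, and it uses the planar Proposition~\ref{prop:planar}. A matching upper bound in $d=4$, and the logarithmic roughness expected in $d=5$, remain open.

\appendix

\section{A Peierls estimate}\label{ap:peierls}

Here we record the form of the argument of Ding and Zhuang \cite{DZ} that we need. For a cube $V\subset\Z^3$, let $H_V^\pm(\si)$ be the energy of $\si|_V$ with `$\pm$' boundary condition, and let $\si^{V,\pm}$ be its minimizer. For a finite connected set $D$, let $\bar D$ be the complement of the infinite component of $\Z^3\setminus D$. A \emph{drop} is a finite connected set with connected complement.

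\begin{proposition}\label{prop:peierls}
There is $\ve_0>0$ such that the following holds for $\ve\le\ve_0$. First, $\PP\{\si_0^+=1\}\ge3/4$. Second, the origin lies in a `$-$' cluster of $\si^+$ of diameter at least $R$ with probability at most $Ce^{-\sqrt R}$. Third, for every cube $V$, with probability at least $1-C|V|e^{-\sqrt R}$, all $\si\le\si^{V,+}$ satisfy
\begin{equation}\label{eq:peierls}
 H_V^+(\si)-H_V^+(\si^{V,+})\ge\sum_D|\pa\bar D|
\end{equation}
where $D$ runs over the `$-$' clusters of $\si|_V$ of diameter at least $R$.
\end{proposition}

\begin{proof}
The first statement is proven in \cite{Im,DZ}. For the others, let $h^A$ be the field with its signs reversed on $A$, and let $\Phi_A$ be the minimum of $H_V^+$ in the field $h^A$. Given the fields outside $A\triangle A'$, the difference $\Phi_A-\Phi_{A'}$ is odd under a reversal of the remaining fields. It is also $2|A\triangle A'|^{1/2}$-Lipschitz in them. So, up to a constant, the process $\Phi_A$ has subgaussian increments with respect to the canonical metric of the Gaussian process $h(A)$.

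By \cite{FFS,Ch}, the probability that some drop $A\ni0$ satisfies $|h(A)|\ge|\pa A|$ tends to zero with $\ve$. Hence $\EE\sup h(A)\le C\ve m$, where the supremum is over the drops that contain a given site and have $|\pa A|\le2m$. These drops have $|A|\le Cm^{3/2}$. Talagrand's comparison theorem, in its tail form \cite{Ta}, now shows that for $u\ge1$ the supremum of $|\Phi_A-\Phi_\emptyset|$ over those contained in $V$ exceeds $C\ve(m+um^{3/4})$ with probability at most $2e^{-u^2}$. Take $u=m^{1/4}$ and sum over $m=2^jR$. For small $\ve$, outside an event of probability $Ce^{-\sqrt R}$,
\begin{equation}\label{eq:drop}
 |\Phi_A-\Phi_\emptyset|\le|\pa A|
\end{equation}
for all drops $A\subset V$ through the given site with $|\pa A|\ge R$.

Let $\si\le\si^{V,+}$. For a `$-$' cluster $D$ of $\si|_V$, let $\si^{(D)}$ equal $\si$ on $D$ and $\si^{V,+}$ elsewhere. The left-hand side of \eqref{eq:peierls} is the sum of the non-negative numbers $H_V^+(\si^{(D)})-\Phi_\emptyset$. All edges of $\pa\bar D$ are unsatisfied in $\si^{(D)}$. Reversing both the spins and the field in $\bar D$ shows that $H_V^+(\si^{(D)})\ge\Phi_{\bar D}+2|\pa\bar D|$. Thus \eqref{eq:drop}, for all sites of $V$, gives \eqref{eq:peierls}. Taking $\si=\si^{V,+}$, using \eqref{eq:drop} at the origin only, and letting $V\uparrow\Z^3$ gives the second statement.
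\end{proof}

\begin{corollary}\label{cor:regular}
Let $\ve\le\ve_0$, let $K$ be large, $R=\lceil\log^3K\rceil$ and $U=[-K^{11},K^{11}]^3$. With probability at least $1-K^{-100}$, the following statements hold, and so do their versions with reversed signs.
\begin{enumerate}
\item[i)] Inequality \eqref{eq:peierls} holds for all cubes $V\subset U$.
\item[ii)] No `$-$' cluster of $\si^+$ of diameter at least $R$ meets $U$. In particular, for cubes $V\subset U$, we have $\si^{V,+}=\si^+$ at distance more than $R$ from $\Z^3\setminus V$.
\item[iii)] Every cube of side at least $\sqrt K$ in $U$ contains an active site.
\item[iv)] Every $A\subset\frac12U$ satisfies $H(\si^A)-H(\si^+)\ge c|A'|^{2/3}$, where $A'$ is the union of the components of $A\cap\cA$ of diameter at least $R$.
\end{enumerate}
\end{corollary}

\begin{proof}
Statements i) and ii) follow from a union bound and the exchange principle. For iii), by ii) activity can be read off from the ground states in cubes of radius $R+1$. A cube of side $\sqrt K$ contains $K$ disjoint such cubes. Their centers are active in this local sense independently, each with probability at least $1/2$. For iv), apply \eqref{eq:peierls} with $V=U$ to $\si^{U,+}$ flipped on $A\cap\cA$. Then use ii) and $|\pa\bar D|\ge c|D|^{2/3}$.
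\end{proof}

\section{Sums of planar paths}\label{ap:planar}

The following elementary statement was used to combine displacements. The paths may be much longer than $r$, and they cannot be reversed.

\begin{proposition}\label{prop:planar}
Consider a family of nearest-neighbor paths in $\Z^2$, of bounded length and closed under translations and under taking subpaths. Let $\cP$ be the set of their displacements. If $\conv\cP$ contains the disc of radius $r\ge1$ around the origin, then every $\eta\in\Z^2$ with $|\eta|\le r$ is a sum of at most $C$ elements of $\cP$, where $C$ is a universal constant.
\end{proposition}

\begin{proof}
Let $\cK=\conv\cP$. Choose two linear functionals in the polar set of $\cK$ whose determinant has maximal modulus, and use them as coordinates $\xi_1,\xi_2$, with supremum norm $\|\cdot\|$. Then $\xi_1,\xi_2\le1$ on $\cK$. By maximality, every functional in the polar set has coefficients of modulus at most one. Hence $\cK\supset\{|\xi_1|+|\xi_2|\le1\}$. The vector $\eta$ and the lattice steps lie in $\cK\cap(-\cK)$, so their norms are at most one.

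Let $\cP_4=\{\xi\in\cP:\|\xi\|\le4\}$. We claim that
\begin{equation}\label{eq:P4}
 \conv\cP_4\supset\{|\xi_1|+|\xi_2|\le1/4\}
\end{equation}
Let $\|\ee\|=1$. Since $\|\ee+(\frac14,\frac14)\|\ge\frac34$, there is $\xi\in\cP$ with
\[
 \ee\cdot\xi\ge\frac{3+m}4\qquad m=-(\xi_1+\xi_2)\ge-2
\]
Cut a path with displacement $\xi$ each time the sum of the coordinates has dropped by at least one since the previous cut. On a complete piece this sum changes by an amount in $[-3,-1]$, and on the last piece by an amount in $(-1,2]$. So there are at most $m+3$ pieces, and their displacements lie in $\cP_4$. One of them has scalar product at least $1/4$ with $\ee$. This proves \eqref{eq:P4}.

By \eqref{eq:P4}, every point $y$ is within distance $8$ of a sum of at most $C\|y\|$ elements of $\cP_4$. Moreover, there are $\xi,\xi'\in\cP_4$ with $|\det(\xi,\xi')|\ge c$. Paths of the family with these displacements stay within distance $5$ of their starting points, because the coordinates of every subpath are at most one.

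Let $j$ be a large constant. Choose $y$, a bounded sum of elements of $\cP_4$, within distance $8$ of $\eta-j\xi-j\xi'$. Concatenate $2j$ copies of the path for $\xi$, starting at $y$. Concatenate $2j$ copies of the path for $\xi'$, ending at $\eta$. The two curves stay within a bounded distance of two transversal segments whose midpoints are at most $8$ apart. For large $j$ they cross, and so they share a lattice site. Following the first curve up to this site, and the second one from there on, gives the required sum.
\end{proof}

\end{document}
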